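\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LIP}{\operatorname{LIP}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\avg}{\operatorname*{avg}}

\title[Piecewise embeddability and the RNP]{Piecewise embeddability of metric measure spaces and the Radon--Nikodym property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the finite dimensional metric measure spaces, in particular the doubling ones, which can be covered almost everywhere by countably many pieces that bi-Lipschitz embed into RNP-spaces. The only obstruction is that curve fragments fail to close up when their coordinates do. We prove that an RNP-target affects piecewise embeddability, and also differentiability, only through its finite dimensional subspaces. For example, a doubling subset of Hilbert space, with any measure, embeds piecewise into every infinite dimensional Banach space.

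Passing to pieces is necessary: we construct a compact doubling subset of Hilbert space with no bi-Lipschitz embedding into $\ell_p$ for any $1\le p<2$. This strengthens the recent negative solution of the Lang--Plaut problem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Differentiation is the standard way to show that a metric space does not bi-Lipschitz embed into a Banach space with the Radon--Nikodym property (RNP). By the work of Cheeger \cite{Ch} and Cheeger--Kleiner \cite{CK}, a PI-space admitting such an embedding is countably rectifiable. Caama\~no, Eriksson-Bique and Soultanis \cite[Theorem 1.2]{CES} recently extended this conclusion to all Lipschitz differentiability spaces (LDS), and Gartland \cite{Ga} had shown that RNP is the right assumption on the target.

Outside the class of LDS, subsets of RNP-spaces need not be rectifiable, and only partial information is available. Embeddability forces tangents to split off the directions of curves, see \cite{DE} and \cite[Theorem 5.1]{CES}. In the other direction, every compact purely $1$-unrectifiable space embeds into an RNP-space \cite{AGPP}. This leaves the question of whether differentiation is the only obstruction.

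A second question is what role the particular target plays. For locally finite metric spaces, Ostrovskii \cite{Os} proved that embeddability depends only on the finite dimensional subspaces of the target. For doubling spaces the central question was that of Lang and Plaut \cite{LP}, which is also a motivation of \cite{CES}: does every doubling subset of $\ell_2$ embed into some $\R^n$? A counterexample was recently given in \cite{OAI}. A positive answer would have placed doubling subsets of $\ell_2$ in every infinite dimensional Banach space, and \cite{OAI} concerns only finite dimensional targets.

In this paper we answer both questions in the almost everywhere sense that is customary for rectifiability. We also show that the answer to the second one changes if the whole space has to be embedded at once.

\subsection{Embeddability}
A metric measure space $(X,\mu)$ \emph{embeds piecewise} into a Banach space $Y$ if, up to a null set, it is a countable union of sets which bi-Lipschitz embed into $Y$. We call $(X,\mu)$ \emph{finite dimensional} if, up to a null set, it is a countable union of sets of finite upper box dimension. This covers doubling metric spaces with arbitrary measures, and all LDS.

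A curve fragment is a Lipschitz map defined on a compact subset of $\R$. We write $\len(\gamma)$ for its length and $\gap(\gamma)$ for the total size of its jumps, see Section \ref{sec:frag}.

\begin{definition}\label{def:hol}
A compact metric space $K$ is \emph{holonomy-free} if there are a Lipschitz map $\varphi:K\to\R^n$ and $c>0$ with the following property. For every $M\ge1$ there is $r>0$ such that
\[
|\varphi(y)-\varphi(x)|+\gap(\gamma)\ge c\,d(x,y)
\]
whenever $d(x,y)\le r$ and $\gamma$ is a fragment in $K$ from $x$ to $y$ with $\len(\gamma)\le M d(x,y)$.
\end{definition}

Thus a small fragment with few gaps must almost close up if its image under $\varphi$ does. Commutators in the Heisenberg group and branching in Laakso spaces are the typical violations. Compact subsets of $\R^n$ are holonomy-free, and so are compact purely $1$-unrectifiable spaces, with $\varphi=0$.

\begin{theorem}\label{thm:char}
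Let $(X,\mu)$ be a finite dimensional metric measure space. The following are equivalent.
\begin{itemize}
\item[(i)] Up to a null set, $X$ is a countable union of sets each of which bi-Lipschitz embeds into some RNP-space.
\item[(ii)] Up to a null set, $X$ is a countable union of holonomy-free compact sets.
\item[(iii)] $X$ embeds piecewise into the reflexive space $(\bigoplus_N\ell_\infty^N)_{\ell_2}$.
\item[(iv)] $X$ embeds piecewise into every Banach space without finite cotype.
\end{itemize}
\end{theorem}

For an LDS these conditions amount to countable rectifiability, by \cite[Theorem 1.2]{CES}. Our next result applies to individual targets. Recall that $E$ is \emph{crudely finitely representable} in $Y$ if, for some $\lambda$, every finite dimensional subspace of $E$ is $\lambda$-isomorphic to a subspace of $Y$.

\begin{theorem}\label{thm:local}
Let $E$ be an RNP-space which is crudely finitely representable in a Banach space $Y$. If a finite dimensional metric measure space embeds piecewise into $E$, then it embeds piecewise into $Y$.
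\end{theorem}

The RNP cannot be omitted. The Laakso space embeds into $L_1$ \cite{CK2}, which is finitely representable in $\ell_1$, but it does not embed piecewise into $\ell_1$ \cite{CK}.

\begin{corollary}\label{cor:local}
Let $(X,\mu)$ be finite dimensional, for instance doubling.
\begin{itemize}
\item[(i)] If $X\subset\ell_2$, then $X$ embeds piecewise into every infinite dimensional Banach space.
\item[(ii)] If the finite subsets of $X$ embed with uniformly bounded distortion into a superreflexive space $Y$, then $X$ embeds piecewise into $Y$. In particular, if $X\subset L_p$ with $1<p<\infty$, then $X$ embeds piecewise into $\ell_p$.
\end{itemize}
\end{corollary}

Indeed, (i) follows from Dvoretzky's theorem. In (ii), $X$ embeds into an ultrapower of $Y$, which is reflexive and finitely representable in $Y$.

In none of the statements above can the conclusion be upgraded to an embedding of the whole space, even if the whole space lies in $\ell_2$.

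\begin{theorem}\label{thm:example}
There is a compact doubling set $K\subset\ell_2$ which admits no bi-Lipschitz embedding into $\ell_p$, or into any $\ell_p$-sum of finite dimensional normed spaces, for any $1\le p<2$.
\end{theorem}

Since every $\R^n$ embeds into $\ell_1$, this contains the negative answer to the Lang--Plaut problem. It also shows that Ostrovskii's theorem fails for doubling spaces, as every finite subset of $K$ embeds almost isometrically into each of these targets. By Corollary \ref{cor:local}(i), no measure on $K$ detects the obstruction. The obstruction is asymptotic uniform convexity of the target, see Theorem \ref{thm:auc}. It is known to play this role for countably branching diamonds \cite{BCD}, which are far from doubling.

\subsection{Finite rank decompositions}
The positive results come from a structure theorem for RNP-valued maps. We say that a map has \emph{finite rank} if its image spans a finite dimensional subspace.

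\begin{theorem}\label{thm:dec}
Let $(X,\mu)$ be finite dimensional, $E$ an RNP-space and $f:X\to E$ Lipschitz. Up to a null set, $X$ is a countable union of compact sets $K$ with the following property. There is $C<\infty$ such that for every $\eta>0$ one can write $f|_K=\sum_{i\ge0}F_i$, where the $F_i:K\to E$ are $C$-Lipschitz and of finite rank, and for all $x,y\in K$ all but three terms of the series
\[
\sum_{i\ge 0}\|F_i(y)-F_i(x)\|
\]
add up to at most $\eta\,d(x,y)$.
\end{theorem}

In particular $f|_K$ factors through an $\ell_1$-sum of finite dimensional subspaces of $E$. This is a nonlinear counterpart of the theorem of Lewis and Stegall \cite{LS} that operators from $L_1$ to an RNP-space factor through $\ell_1$.

The proof starts from the fragment-wise differential of \cite{BES,CES}. We regard it as a first order jet with respect to a metric in which fragments are cheap and gaps are expensive, and we glue these jets by a partition of unity in that metric. The difficulty is that the new metric has no uniform doubling constant. We overcome it by averaging exponential weights over a long range of scales, in the spirit of \cite{KLMN,LN}.

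\subsection{Applications and further discussion}
An LDS is called a $Y$-LDS if its $Y$-valued Lipschitz maps are differentiable almost everywhere. Which targets a given LDS differentiates is a question raised in \cite{CES}, and Bate and Wald \cite{BW} ask when differentiability for one target implies it for another. Within the class of RNP-spaces, the answer depends only on finite dimensional subspaces.

\begin{theorem}\label{thm:diff}
Let $E$ be an RNP-space which is crudely finitely representable in a Banach space $Y$. Then every $Y$-LDS is an $E$-LDS.
\end{theorem}

For example, $\ell_p$-LDS and $L_p$-LDS are the same for $1<p<\infty$. Our methods leave the following global questions open.

\begin{problem}
Does every doubling subset of $\ell_2$ bi-Lipschitz embed into $\ell_p$ when $p>2$? Does every doubling subset of an RNP-space bi-Lipschitz embed into a reflexive space?
\end{problem}

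\section{Preliminaries}

\subsection{Notation and conventions}
Metric measure spaces are complete and separable, and carry a Borel regular measure that is finite on bounded sets. Banach spaces are real. We write $\LIP(h)$ for the Lipschitz constant of a map $h$ and $\Lip h(x)$ for its pointwise Lipschitz constant. When a pair $x,y$ is fixed, we abbreviate $\Delta h=h(y)-h(x)$.

An $s$-net of $K$ is a subset within distance $s$ of every point of $K$. The set $K$ has finite upper box dimension if, for some $Q\ge1$ and all small $s$, it has an $s$-net with at most $s^{-Q}$ points. Its closure is then compact and has the same property.

If a map on a compact set is bi-Lipschitz on all pairs with $d(x,y)\le\delta$, with uniform constants, then the set splits into finitely many pieces on which the map is bi-Lipschitz. We will therefore only check embeddings at small scales.

\begin{lemma}\label{lem:codim}
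An infinite dimensional Banach space $Y$ is crudely finitely representable in each of its closed subspaces $Y_1$ of finite codimension.
\end{lemma}
\begin{proof}
Write $Y\cong\R^n\oplus Y_1$ and let $G\subset Y_1$ be finite dimensional. Take finitely many norm one functionals which norm $G$ up to a factor $2$, and an $n$-dimensional subspace $G'\subset Y_1$ of their common kernel. Then $\|g+g'\|\ge\|g\|/2$ for $g\in G$ and $g'\in G'$. Hence $G'+G$ is isomorphic to $\R^n\oplus G$, with a constant depending only on $n$.
\end{proof}

\subsection{Curve fragments and gap metrics}\label{sec:frag}
Let $K$ be a compact metric space. A \emph{fragment} in $K$ from $x$ to $y$ is a Lipschitz map $\gamma:I\to K$, where $I\subset\R$ is compact, $\gamma(\min I)=x$ and $\gamma(\max I)=y$. We set
\[
\len(\gamma)=\int_I|\gamma'|\,dt,\qquad \gap(\gamma)=\sum_{(a,b)}d(\gamma(a),\gamma(b)),
\]
where $|\gamma'|$ is the metric speed and $(a,b)$ runs over the bounded components of $\R\setminus I$. If $h$ is a Banach-valued Lipschitz map and $\|(h\circ\gamma)'\|\le\kappa|\gamma'|$ almost everywhere, then
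\begin{equation}\label{eq:ftc}
\|h(y)-h(x)\|\le\kappa\len(\gamma)+\LIP(h)\gap(\gamma).
\end{equation}
To see this, compose with a functional, extend affinely over the gaps and integrate. In particular the image of $\gamma$ has diameter at most $\len(\gamma)+\gap(\gamma)$.

For $0<\eps<1$ define the \emph{gap metric} of $K$ by
\[
d_\eps(x,y)=\inf\{\eps\len(\gamma)+\gap(\gamma):\ \gamma\text{ is a fragment in $K$ from $x$ to $y$}\}.
\]
It satisfies $\eps d\le d_\eps\le d$.

\begin{lemma}\label{lem:hol}
$K$ is holonomy-free if and only if there are a Lipschitz map $\varphi:K\to\R^n$, a constant $c>0$ and radii $r(\eps)>0$ such that for all $0<\eps<1$
\begin{equation}\label{eq:hol}
|\Delta\varphi|+d_\eps(x,y)\ge c\,d(x,y)\qquad\text{whenever }d(x,y)\le r(\eps).
\end{equation}
\end{lemma}
\begin{proof}
Definition \ref{def:hol} with $M\ge c/\eps$ gives \eqref{eq:hol}, since fragments longer than $Md(x,y)$ have $\eps\len(\gamma)\ge c\,d(x,y)$. Conversely, \eqref{eq:hol} with $\eps\le c/(2M)$ gives Definition \ref{def:hol} with constant $c/2$.
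\end{proof}

We approximate $d_\eps$ by metrics which are exactly $\eps d$ at small scales. Constructions of this type are standard, cf.\ \cite{AGPP,BES,Ch}. Let $\rho_{\eps,\delta}(x,y)$ be the least cost (as an infimum) of a finite chain in $K$ from $x$ to $y$, where a step of length $s$ costs $\eps s$ if $s\le\delta$, and $s$ otherwise. This is a metric, and
\begin{equation}\label{eq:chain}
\eps d\le\rho_{\eps,\delta}\le d,\qquad \rho_{\eps,\delta}(x,y)=\eps\,d(x,y)\ \text{ if }d(x,y)\le\delta.
\end{equation}

\begin{lemma}\label{lem:chain}
Given $0<\eps<1$ and $\eta>0$, we have $d_\eps\le\rho_{\eps,\delta}+\eta$ on $K\times K$ for all sufficiently small $\delta$.
\end{lemma}
\begin{proof}
Otherwise there are $\delta_j\to0$, $x_j\to x$, $y_j\to y$ and chains from $x_j$ to $y_j$ of cost $c_j\le d_\eps(x_j,y_j)-\eta$. Let $l_j\le\diam(K)/\eps$ be the total length of the $j$th chain, and $g_j$ the total length of its steps longer than $\delta_j$. Then $c_j=\eps l_j+(1-\eps)g_j$.

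Parametrize the chain by length, as a $1$-Lipschitz map on a finite set $I_j\subset[0,l_j]$. Along a subsequence $l_j\to l$, and the graphs converge in the Hausdorff metric to the graph of a $1$-Lipschitz fragment $\gamma:I\to K$ from $x$ to $y$, with $\min I=0$ and $\max I=l$. Every gap of $I$ is a limit of gaps of $I_j$, and these are eventually longer than $\delta_j$. Hence $l-|I|\le\liminf g_j$, and
\[
d_\eps(x,y)\le\eps|I|+(l-|I|)=\eps l+(1-\eps)(l-|I|)\le\liminf_j c_j .
\]
This contradicts the continuity of $d_\eps$.
\end{proof}

\subsection{Fragment-wise charts}
The following statement combines the existence of fragment-wise charts \cite[Theorem 5.5]{BES} with the differentiation theorem \cite[Theorem 1.5]{CES}.

\begin{theorem}\label{thm:cited}
A metric measure space $(X,\mu)$ of finite Hausdorff dimension is covered, up to a null set, by countably many Borel sets $U$, each with a Lipschitz map $\varphi:X\to\R^n$, $n\ge0$, such that the following holds. For every Lipschitz map $f$ from $X$ to an RNP-space $E$, there are a null set $U_0$ and a measurable map $L:U\to\mathcal L(\R^n,E)$ such that
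\begin{equation}\label{eq:rule}
(f\circ\gamma)'(t)=L_{\gamma(t)}\big((\varphi\circ\gamma)'(t)\big)\quad\text{for a.e. }t
\end{equation}
for every fragment $\gamma$ in $U\setminus U_0$.
\end{theorem}

The map $L$ built in \cite[Section 3.1]{CES} has separable range and Borel coordinates with respect to a norming sequence, so it is measurable by Pettis' theorem. The cited papers use bi-Lipschitz fragments. This makes no difference: by \cite[Lemma 4]{Ki}, the domain of any fragment is, up to a null set, the union of $\{|\gamma'|=0\}$ and countably many compact sets on which $\gamma$ is bi-Lipschitz.

\begin{definition}
A Lipschitz map $f$ from a compact metric space $K$ to a Banach space $E$ is \emph{tame} if there are a Lipschitz map $\varphi:K\to\R^n$ and a continuous map $L:K\to\mathcal L(\R^n,E)$ such that \eqref{eq:rule} holds for every fragment in $K$. In this case we write
\[
R(x,y)=f(y)-f(x)-L_x(\varphi(y)-\varphi(x)),\qquad \Lambda=1+\LIP(f)+\|L\|_\infty\LIP(\varphi).
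\]
\end{definition}

Clearly $\|R(x,y)\|\le\Lambda d(x,y)$. Applying Theorem \ref{thm:cited} on compact sets of finite box dimension, and then Lusin's theorem to $L$, we get the following.

\begin{lemma}\label{lem:tame}
Let $(X,\mu)$ be finite dimensional, $A\subset X$ closed, and $f$ a Lipschitz map from $A$ to an RNP-space. Up to a null set, $A$ is a countable union of compact sets of finite upper box dimension on which $f$ is tame.
\end{lemma}

For tame maps the remainder is controlled by the gap metric, with a constant independent of $\eps$.

\begin{lemma}\label{lem:jet}
Let $f:K\to E$ be tame and $0<\eps<1$. There is $r>0$ such that, whenever $d(x,y)\le r$,
\[
\|R(x,y)\|\le\Lambda\,d_\eps(x,y)\qquad\text{and}\qquad\|L_y-L_x\|\LIP(\varphi)\le\eps .
\]
\end{lemma}
\begin{proof}
Choose $r$ so that the second inequality holds for all pairs at distance at most $2r/\eps$. If $d(x,y)\le r$, then only fragments with $\eps\len(\gamma)+\gap(\gamma)\le2r$ matter in the definition of $d_\eps(x,y)$. They stay within distance $2r/\eps$ of $x$. By \eqref{eq:rule}, we may apply \eqref{eq:ftc} to $h=f-L_x\circ\varphi$ with $\kappa=\eps$. This gives $\|R(x,y)\|\le\eps\len(\gamma)+\Lambda\gap(\gamma)$, and $\Lambda\ge1$.
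\end{proof}

\subsection{Lipschitz differentiability spaces}\label{sec:lds}
The space $(X,\mu)$ is a $Y$-LDS if it is covered, up to a null set, by countably many charts $(U,\psi:X\to\R^n)$ with the following property: for each Lipschitz $f:X\to Y$ and a.e.\ $x\in U$ there is a unique linear $T:\R^n\to Y$ with $\Lip(f-T\circ\psi)(x)=0$. For $Y=\R$ this is an LDS.

An LDS is pointwise doubling \cite{BS}. Thus almost every $x$ satisfies $\mu(B(x,r))\ge r^Q$ for some $Q$ and all small $r$, and a packing argument shows that $(X,\mu)$ is finite dimensional. We also use the following facts about a $Y$-LDS with $Y\ne\{0\}$, all of which can be found in \cite[Section 2.2]{BW}; see also \cite{BL,BS}.
\begin{itemize}
\item[(D1)] $X$ is an LDS, and every measurable subset of $X$ is a $Y$-LDS.
\item[(D2)] If $K\subset X$ is measurable, then almost every $x\in K$ has the property that $\Lip(h|_K)(x)=\Lip h(x)$ for all Banach-valued Lipschitz maps $h$ on $X$.
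\item[(D3)] If $G_j:X\to Y$ are uniformly Lipschitz and converge pointwise to $G$, then $\|\Lip G\|_{L^\infty}\le\liminf_j\|\Lip G_j\|_{L^\infty}$.
\end{itemize}

\section{Finite rank decomposition}\label{sec:dec}

Throughout this section $K$ is a compact metric space of finite upper box dimension, with exponent $Q$, and $f:K\to E$ is tame. The Banach space $E$ is arbitrary.

\subsection{Approximation by maps of finite rank}
The following proposition is the main step. The point is that $C_0$ does not depend on $\eta$.

\begin{proposition}\label{prop:approx}
Let $C_0=(28Q+43)\Lambda$. For every $\eta>0$ there are $\delta>0$ and a $C_0$-Lipschitz map $S:K\to E$ of finite rank such that $\|S-f\|_\infty\le\eta$ and
\begin{equation}\label{eq:flat}
\|\Delta S-L_x\Delta\varphi\|\le\eta\,d(x,y)\qquad\text{whenever }d(x,y)\le\delta .
\end{equation}
\end{proposition}
\begin{proof}
Let $\eps\in(0,1)$ be small, and let $r$ be given by Lemma \ref{lem:jet}. Choose $b\ge e$ so large that $K$ has a $b^{-2}$-net $\mathcal N$ with at most $b^{2Q}$ points, and
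\[
\tau:=e\,b^{2Q}e^{-b\eps r}\quad\text{satisfies}\quad \tau\le\eps,\qquad \tau b^2\diam(K)\le1 .
\]
By Lemma \ref{lem:chain} there is $\delta\le\min\{r,b^{-2}\}$ such that $\rho=\rho_{\eps,\delta}$ satisfies $d_\eps\le\rho+b^{-2}$.

\emph{The weights.} For $\beta\in[b,b^2]$, $x\in K$ and $z\in\mathcal N$ put
\[
Z_\beta(x)=\sum_{z\in\mathcal N}e^{-\beta\rho(x,z)},\qquad p_\beta(x,z)=\frac{e^{-\beta\rho(x,z)}}{Z_\beta(x)}.
\]
By \eqref{eq:chain},
\begin{equation}\label{eq:tail}
e^{-1}\le Z_\beta(x)\le b^{2Q},\qquad\sum_{z:\,d(x,z)>r}p_\beta(x,z)\le\tau .
\end{equation}
Denote by $\langle\,\cdot\,\rangle$ the average over $\beta\in[b,b^2]$ with respect to the probability measure $d\beta/(\beta\log b)$. Since $\partial_\beta\log Z_\beta(x)=-\sum_zp_\beta(x,z)\rho(x,z)$, we have
\begin{equation}\label{eq:mean}
\Big\langle\beta\sum_zp_\beta(x,z)\rho(x,z)\Big\rangle=\frac{\log Z_b(x)-\log Z_{b^2}(x)}{\log b}\le2Q+1 .
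\end{equation}
Set $m_\beta(x)=\beta\sum_zp_\beta(x,z)\|R(z,x)\|$. If $d(x,z)\le r$, then Lemma \ref{lem:jet} gives $\|R(z,x)\|\le\Lambda(\rho(x,z)+b^{-2})$. By \eqref{eq:tail}, the other $z$ contribute at most $\beta\tau\Lambda\diam(K)\le\Lambda$ to $m_\beta(x)$. Hence \eqref{eq:mean} yields
\begin{equation}\label{eq:m}
\langle m_\beta(x)\rangle\le M:=(2Q+3)\Lambda\qquad\text{for every }x\in K.
\end{equation}

\emph{The map.} Let $A_z(x)=f(z)+L_z(\varphi(x)-\varphi(z))=f(x)-R(z,x)$, and define
\[
S_\beta(x)=\sum_{z\in\mathcal N}p_\beta(x,z)A_z(x),\qquad S=\langle S_\beta\rangle .
\]
The map $S$ takes values in the span of the vectors $f(z)$ and the spaces $L_z(\R^n)$, $z\in\mathcal N$, so it has finite rank. Moreover
\begin{equation}\label{eq:sup}
\|S_\beta(x)-f(x)\|\le m_\beta(x)/\beta ,
\end{equation}
and so $\|S-f\|_\infty\le M/b$.

\emph{The estimates.} Fix $x,y\in K$. Suppose first that $\beta\rho(x,y)\le1$. The ratio $p_\beta(y,z)/p_\beta(x,z)$ lies between $e^{-2\beta\rho(x,y)}$ and $e^{2\beta\rho(x,y)}$, so
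\[
|p_\beta(y,z)-p_\beta(x,z)|\le7\beta\rho(x,y)\,p_\beta(x,z).
\]
Since the weights sum to one,
\[
\Delta S_\beta=\sum_zp_\beta(y,z)L_z\Delta\varphi-\sum_z\big(p_\beta(y,z)-p_\beta(x,z)\big)R(z,x).
\]
Therefore
\begin{equation}\label{eq:near}
\Big\|\Delta S_\beta-\sum_zp_\beta(y,z)L_z\Delta\varphi\Big\|\le7m_\beta(x)\rho(x,y).
\end{equation}
If instead $\beta\rho(x,y)>1$, then \eqref{eq:sup} gives $\|\Delta S_\beta-\Delta f\|\le(m_\beta(x)+m_\beta(y))\rho(x,y)$. In both cases
\[
\|\Delta S_\beta\|\le\big(\Lambda+7m_\beta(x)+7m_\beta(y)\big)d(x,y).
\]
Averaging and using \eqref{eq:m}, we obtain $\LIP(S)\le\Lambda+14M=C_0$.

Finally let $d(x,y)\le\delta$. Then $\rho(x,y)=\eps d(x,y)$, and \eqref{eq:near} applies for every $\beta\in[b,b^2]$. By Lemma \ref{lem:jet} and \eqref{eq:tail}, the sum in \eqref{eq:near} differs from $L_x\Delta\varphi$ by at most $(2\eps+2\Lambda\tau)d(x,y)$. Thus
\[
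\|\Delta S-L_x\Delta\varphi\|\le(2+2\Lambda+7M)\,\eps\,d(x,y).
\]
The claim follows by taking $\eps$ small and then $b$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dec}}
By Lemma \ref{lem:tame}, the theorem follows from the next, more precise, statement.

\begin{proposition}\label{prop:dec}
For every $\eta>0$ there are scales $\infty=\delta_{-1}>\delta_0>\delta_1>\dots\to0$ and $2C_0$-Lipschitz maps $F_i:K\to E$ of finite rank such that $\sum_i\|F_i\|_\infty<\infty$, $f=\sum_{i\ge0}F_i$, and the following holds. If $\delta_k<d(x,y)\le\delta_{k-1}$, then
\begin{equation}\label{eq:three}
\sum_{i\notin\{0,k,k+1\}}\|\Delta F_i\|\le\eta\,d(x,y).
\end{equation}
If moreover $k\ge1$, then
\begin{equation}\label{eq:two}
\|R(x,y)-\Delta F_k-\Delta F_{k+1}\|\le2\eta\,d(x,y).
\end{equation}
\end{proposition}
\begin{proof}
Recursively for $i\ge0$, apply Proposition \ref{prop:approx} with accuracy
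\[
\eta_i=2^{-i}\min\{1,\delta_{i-1}\}\,\eta/6 .
\]
This gives a map $S_i$ and a scale $\delta_i$, which we may take to be at most $\delta_{i-1}/2$. Put $F_0=S_0$ and $F_i=S_i-S_{i-1}$.

Let $\delta_k<d(x,y)\le\delta_{k-1}$. If $1\le i\le k-1$, then \eqref{eq:flat} applies to both $S_i$ and $S_{i-1}$, so $\|\Delta F_i\|\le(\eta_i+\eta_{i-1})d(x,y)\le2^{-i}\eta\,d(x,y)$. If $i\ge k+2$, then
\[
\|\Delta F_i\|\le2(\eta_i+\eta_{i-1})\le2^{-i}\eta\,\delta_{i-2}\le2^{-i}\eta\,d(x,y).
\]
This proves \eqref{eq:three}. For $k\ge1$ we also have $\|\Delta F_0-L_x\Delta\varphi\|\le\eta\,d(x,y)$, and \eqref{eq:two} follows.
\end{proof}

\section{Subsets of RNP Banach spaces}

In this section we prove Theorems \ref{thm:char}, \ref{thm:local} and \ref{thm:diff}.

\subsection{Changing the target}
We move each term of the decomposition into $Y$ by its own linear map. By \eqref{eq:two}, it suffices to prevent cancellation between consecutive terms. The use of weak$^*$ limits for this purpose goes back to Ostrovskii \cite{Os}.

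\begin{lemma}\label{lem:place}
Let $E_1\subset E_2\subset\dots$ be finite dimensional subspaces of $E$, each $\lambda$-isomorphic to a subspace of $Y$, and let $\sigma>0$. There are linear maps $T_i:E_i\to Y$ with $\|T_i\|\le\lambda$ such that for all $k\ge1$, $b\in E_k$ and $c\in E_{k+1}$,
\[
\|b+c\|\le9\|T_kb+T_{k+1}c\|+9\sigma(\|b\|+\|c\|).
\]
\end{lemma}
\begin{proof}
Take linear maps $U_j:E_j\to Y$ with $\|e\|\le\|U_je\|\le\lambda\|e\|$, and fix a free ultrafilter. For $e\in\bigcup_iE_i$ let $Ue\in Y^{**}$ be the weak$^*$ limit of $U_je$ along the ultrafilter, and let $\nu(e)$ be the limit of $\|U_je-Ue\|$. Then $U$ is linear, $\nu$ is a seminorm, and
\[
\|e\|\le\|Ue\|+\nu(e).
\]
On the unit ball of each $E_i$, the convergence to $\nu$ is uniform, and so is the convergence of $y^*(U_je)$ for fixed $y^*\in Y^*$.

We choose finite sets $\Phi_1\subset\Phi_2\subset\dots$ in the unit ball of $Y^*$, and maps $T_i$, in turn. First take $\Phi_i$ which norms the finite dimensional subspace $UE_{i+1}+T_{i-1}E_{i-1}$ of $Y^{**}$ up to a factor $2$; for $i=1$ the second summand is omitted. Then take $T_i=U_j|_{E_i}$, with $j\ge i$ chosen so that for all $e\in E_i$ and $y^*\in\Phi_i$
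\[
|\langle T_ie-Ue,y^*\rangle|\le\sigma\|e\|,\qquad\nu(e)\le\|T_ie-Ue\|+\sigma\|e\| .
\]

Put $w=T_kb+T_{k+1}c$ and $s=\sigma(\|b\|+\|c\|)$. Testing with $\Phi_k$ and with $\Phi_{k+1}$, respectively, gives
\[
\|U(b+c)\|\le2\|w\|+2s,\qquad\|T_kb+Uc\|\le2\|w\|+2s .
\]
Hence $\|T_kb-Ub\|\le4\|w\|+4s$ and $\|T_{k+1}c-Uc\|\le3\|w\|+2s$. We conclude that $\|b+c\|\le\|U(b+c)\|+\nu(b)+\nu(c)\le9\|w\|+9s$.
\end{proof}

\begin{proposition}\label{prop:transfer}
Let $K$ be compact of finite upper box dimension, $f:K\to E$ tame, and $E$ crudely finitely representable in $Y$. For every $\theta>0$ there are $\delta>0$ and a Lipschitz map $G:K\to Y$ such that
\begin{equation}\label{eq:transfer}
\|R(x,y)\|\le9\|\Delta G\|+\theta\,d(x,y)\qquad\text{whenever }d(x,y)\le\delta .
\end{equation}
Moreover, $G$ is a uniform limit of uniformly Lipschitz maps $G_j$ with $\Lip G_j\le\theta$ at every point.
\end{proposition}
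\begin{proof}
Let $\lambda$ be the constant of finite representability, and let $\eta>0$ be small. Take $F_i$ from Proposition \ref{prop:dec}, and let $E_i$ be the span of the images of $F_1,\dots,F_i$. Take $T_i$ from Lemma \ref{lem:place} with $\sigma=\eta$, and set
\[
G_j=\sum_{i=1}^jT_i\circ F_i,\qquad G=\lim_jG_j,\qquad\delta=\delta_0 .
\]
By \eqref{eq:three}, we have $\LIP(G_j)\le\lambda(4C_0+\eta)$, and $\|\Delta G_j\|\le\lambda\eta\,d(x,y)$ when $d(x,y)\le\delta_j$.

Let $\delta_k<d(x,y)\le\delta_{k-1}$ with $k\ge1$. Then $\Delta G$ differs from $T_k\Delta F_k+T_{k+1}\Delta F_{k+1}$ by at most $\lambda\eta\,d(x,y)$. Together with \eqref{eq:two} and Lemma \ref{lem:place}, this gives
\[
\|R(x,y)\|\le9\|\Delta G\|+(2+9\lambda+36C_0)\,\eta\,d(x,y).
\]
Since $\lambda$ and $C_0$ do not depend on $\eta$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
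If $\dim Y<\infty$, then $E$ is isomorphic to a subspace of $Y$, so assume $\dim Y=\infty$. Bi-Lipschitz embeddings extend to closures. By Lemma \ref{lem:tame} it therefore suffices to treat a compact set $K$ of finite upper box dimension with a tame map $f:K\to E$ satisfying $\|\Delta f\|\ge d(x,y)$.

Let $\varphi:K\to\R^n$ be the associated map, and write $Y\cong\R^n\oplus Y_1$. By Lemma \ref{lem:codim}, $E$ is crudely finitely representable in $Y_1$. Proposition \ref{prop:transfer} with $\theta=1/2$ provides a Lipschitz map $G:K\to Y_1$ such that
\[
\tfrac12d(x,y)\le\|L\|_\infty|\Delta\varphi|+9\|\Delta G\|\qquad\text{whenever }d(x,y)\le\delta .
\]
Thus $(\varphi,G):K\to\R^n\oplus Y_1$ is bi-Lipschitz at small scales.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
We may assume $Y\ne\{0\}$. Let $X$ be a $Y$-LDS and $f:X\to E$ Lipschitz. By Section \ref{sec:lds}, $X$ is finite dimensional. Let $K$ be one of the sets given by Lemma \ref{lem:tame}, and extend $\varphi$ to a Lipschitz map on $X$.

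Given $\theta>0$, take $G$ from Proposition \ref{prop:transfer}. By (D1) and (D3), applied on $K$, we have $\Lip G\le\theta$ almost everywhere. Then \eqref{eq:transfer} gives
\[
\Lip\big((f-L_x\circ\varphi)|_K\big)(x)\le10\theta\qquad\text{for a.e. }x\in K.
\]
Letting $\theta\to0$ along a sequence and using (D2), we get $\Lip(f-L_x\circ\varphi)(x)=0$ for almost every $x\in K$. The map $\varphi$ is differentiable almost everywhere with respect to the charts of $X$, hence so is $f$. Uniqueness of the differential follows from the scalar case by composing with functionals.
\end{proof}

\subsection{Proof of Theorem \ref{thm:char}}
(i)$\Rightarrow$(ii). By Lemma \ref{lem:tame} it suffices to consider a compact set $K$ with a tame map satisfying $\|\Delta f\|\ge d(x,y)$. For each $\eps$, Lemma \ref{lem:jet} gives
\[
d(x,y)\le\|L\|_\infty|\Delta\varphi|+\Lambda\,d_\eps(x,y)
\]
at small scales. By Lemma \ref{lem:hol}, $K$ is holonomy-free.

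(ii)$\Rightarrow$(iii). Let $K$ satisfy \eqref{eq:hol}. We use Fr\'echet-type coordinates on successive ranges of scales, as in \cite{BaLa}, but for the chain metrics. Put $\eps_i=2^{-i}$, $r_1=r(\eps_1)$ and $r_2=\min\{r(\eps_2),r_1/2\}$. Given $r_i$ and $r_{i+1}$, use Lemma \ref{lem:chain} to choose $\delta_i$ such that $\rho_i=\rho_{\eps_i,\delta_i}$ satisfies $d_{\eps_i}\le\rho_i+cr_{i+1}/4$. Then set
\[
r_{i+2}=\min\{r(\eps_{i+2}),\delta_i,r_{i+1}/2\}.
\]
Let $\mathcal N_i$ be a finite $(cr_{i+1}/8)$-net of $K$, and define $H_i:K\to\ell_\infty(\mathcal N_i)$ by
\[
H_i(x)=\big(\min\{\rho_i(x,z),r_i\}\big)_{z\in\mathcal N_i}.
\]

Suppose $r_{k+1}<d(x,y)\le r_k$. We have $\|\Delta H_i\|\le\min\{\rho_i(x,y),r_i\}$ for all $i$. This is at most $2^{-i}d(x,y)$ for $i\le k-2$, by \eqref{eq:chain}. It is at most $d(x,y)$ for $i=k-1,k$, and at most $2^{k+1-i}d(x,y)$ for $i\ge k+1$. Hence $\sum_i\|\Delta H_i\|\le5d(x,y)$.

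On the other hand, the coordinate of a point $z\in\mathcal N_k$ closest to $x$ gives
\[
\|\Delta H_k\|\ge\rho_k(x,y)-cr_{k+1}/4\ge d_{\eps_k}(x,y)-c\,d(x,y)/2 .
\]
By \eqref{eq:hol}, $|\Delta\varphi|+\|\Delta H_k\|\ge c\,d(x,y)/2$. So $(\varphi,H_1,H_2,\dots)$ is bi-Lipschitz at small scales into $\R^n\oplus(\bigoplus_i\ell_\infty(\mathcal N_i))_{\ell_2}$, which is isomorphic to a subspace of the space in (iii).

(iii)$\Rightarrow$(iv). Every Banach space is finitely representable in every space without finite cotype \cite{MP}, so Theorem \ref{thm:local} applies.

(iv)$\Rightarrow$(i). The space in (iii) is reflexive and does not have finite cotype. \qed

\section{A doubling subset of Hilbert space}

The modulus of asymptotic uniform convexity of an infinite dimensional Banach space $Y$ is
\[
\bar\delta_Y(t)=\inf_{\|y\|=1}\ \sup_Z\ \inf_{z\in Z,\ \|z\|\ge t}\|y+z\|-1,
\]
where $Z$ runs over the closed subspaces of finite codimension, see \cite{JLPS}. It is non-negative and non-decreasing. An infinite dimensional $\ell_p$-sum of finite dimensional spaces has the RNP and satisfies $\bar\delta_Y(t)\ge(1+t^p)^{1/p}-1$. Theorem \ref{thm:example} is therefore a consequence of the following.

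\begin{theorem}\label{thm:auc}
There is a compact doubling set $K\subset\ell_2$ with the following property. If $K$ embeds with distortion $D$ into an infinite dimensional RNP-space $Y$, then
\[
\bar\delta_Y(t)\le44D^3t^2\qquad\text{for all }0<t\le1/(10D).
\]
\end{theorem}

We place many coloured sheets over a plane, in such a way that any two colours meet somewhere but few meet at any one place. Near an extremal derivative, the images of the sheets are almost parallel. As far as we know, coloured crossing strips and a two-step extremal choice of derivative are the mechanism of \cite{OAI}, and we claim no novelty for them. We add ramps joining the sheets, and we iterate the construction on the ramps. A ramp is longer than its base only by a second order amount, while asymptotic convexity stretches its image by more.

\subsection{The construction}
Fix a unit vector $e_0\in\ell_2$. A \emph{plate} is a set
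\[
P=\{o+sv+te_0:(s,t)\in\Omega\},
\]
where $o\in\ell_2$, $v$ is a unit vector orthogonal to $e_0$, and $\Omega\subset\R^2$ is a finite union of closed, non-degenerate, axis-parallel rectangles. We call $v$ the \emph{direction} of $P$. A unit vector is \emph{fresh} if it is orthogonal to all vectors used earlier in the construction.

Fix a sequence of triples $(m_k,N_k,W_k)$ of positive integers in which every triple with $m\ge10$, $N\ge2$ and $m\mid W$ occurs infinitely often, and no other triple occurs. Let $K_0$ be a single plate and $r_0=1$. Suppose that $K_{k-1}$ is a finite union of disjoint plates. Choose $r=r_k\le r_{k-1}/10$ so small that these plates are at mutual distance at least $1000r$, and write $(m,N,W)=(m_k,N_k,W_k)$.

For each plate $P$ of $K_{k-1}$ we do the following. Use the coordinates $\pi(s,t)=o+r(sv+te_0)$. A \emph{cell} is a translate of $[0,NW]\times[0,N]$ by an element of $NW\Z\times N\Z$ whose image under $\pi$ lies in $P$. For $1\le i\le N$, the \emph{horizontal} and \emph{vertical strips} of colour $i$ in a cell are the corresponding translates of
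\[
[0,NW]\times[i-1,i]\qquad\text{and}\qquad[(i-1)W,iW]\times[0,N].
\]
Divide each vertical strip into \emph{columns} of width $m$. Choose fresh vectors $g_1,\dots,g_N$, and add the following plates.
\begin{itemize}
\item The \emph{sheet} of colour $i$ consists of the points $\pi(s,t)+rg_i$, where $(s,t)$ lies in a horizontal or vertical strip of colour $i$ of some cell.
\item Whenever a horizontal strip of colour $i$ crosses a column of colour $j\ne i$ in a rectangle $[s_0,s_0+m]\times[t_0,t_0+1]$, we take a further fresh vector $g$ and add the \emph{ramp}
\[
\big\{\pi(s_0+m\tau,t)+r\big((1-\tau)g_i+\tau g_j+g/m\big):\ 0\le\tau\le1,\ t_0\le t\le t_0+1\big\}.
\]
\end{itemize}
Sheets have direction $v$, and the ramp above has direction $(mv+g_j-g_i)/\sqrt{m^2+2}$. Because of the fresh vectors, all old and new plates are pairwise disjoint. Let $K_k$ be their union, and let $K$ be the closure of $\bigcup_kK_k$.

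\begin{lemma}
The set $K$ is compact and doubling.
\end{lemma}
\begin{proof}
A plate added at stage $k$ lies within $2r_k$ of its parent. So $K$ lies within $3r_{k+1}$ of the compact set $K_k$ for every $k$, and $K$ is compact.

Consider a ball $B(x,\varrho)$, and let $k\ge0$ be minimal with $30r_{k+1}\le\varrho$. Then $K\cap B(x,\varrho)$ lies within $\varrho/10$ of $K_k\cap B(x,2\varrho)$. It suffices to show that the latter set is contained in a bounded number of planes. This is clear if $k=0$. If $k\ge1$, then $B(x,2\varrho)$ has diameter less than $120r_k$. Among the plates of $K_k$, it can thus meet only one plate $P$ of $K_{k-1}$ and the plates added over $P$ at stage $k$. Its orthogonal projection onto the plane of $P$ meets a bounded number of strips and of crossing rectangles, since all of these have sides at least $r_k$. Hence the ball meets a bounded number of sheets and ramps.
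\end{proof}

\subsection{Proof of Theorem \ref{thm:auc}}
Let $f:K\to Y$ satisfy $\|x-x'\|\le\|f(x)-f(x')\|\le D\|x-x'\|$. Fix an integer $m\ge10$ and put $\bar\delta=\bar\delta_Y(1/(mD))$. We will prove that
\begin{equation}\label{eq:goal}
\bar\delta\le11D/m^2 .
\end{equation}
The theorem then follows by taking $m=\lfloor1/(tD)\rfloor$.

\emph{Step 1: extremal derivatives.} By the RNP, on each plate $f$ has derivatives $\partial_1f$ along the direction of the plate, and $\partial_2f$ along $e_0$, almost everywhere. Let $\mathcal D\subset Y\times Y$ be the union, over all plates of the construction, of the essential ranges of $(\partial_1f,\partial_2f)$. Put
\[
\Gamma=\sup\{\|a\|:(a,b)\in\mathcal D\}\in[1,D].
\]
Then $f$ is $\Gamma$-Lipschitz on every segment of a ramp that is parallel to the direction of the ramp.

Let $\mathcal C$ be the closed convex hull of $\{a:(a,b)\in\mathcal D\}$. In an RNP-space, the functionals which strongly expose $\mathcal C$ are norm dense in $Y^*$ \cite{Ph}. Perturbing a norm one functional whose supremum on $\mathcal C$ is close to $\Gamma$, we find $\Psi\in Y^*$ which strongly exposes $\mathcal C$ at a point $y$ with $\|y\|\ge(1-m^{-2})\Gamma$. Since $\|y\|\le D$, there is a closed subspace $Z$ of finite codimension such that
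\begin{equation}\label{eq:auc}
\|y+z\|\ge(1-m^{-2})\,\Gamma\,(1+\bar\delta-m^{-2})\qquad\text{for all }z\in Z\text{ with }\|z\|\ge1/m .
\end{equation}

Let $q:Y\to Y/Z$ be the quotient map. Equip $Y/Z$ with a Euclidean norm $|\cdot|$ that dominates the quotient norm, and choose $B\ge1$ with $|qu|\le B\|u\|$ for all $u\in Y$. Fix $N\ge2$ such that among any $N$ points in a ball of radius $4BD$ in $Y/Z$, some two are within distance $1/m$.

Consider all limits of sequences $qb_n$, where $(a_n,b_n)\in\mathcal D$ and $\Psi(a_n)\to\Psi(y)$. They form a non-empty compact subset of $Y/Z$. Let $w$ be an element of largest Euclidean norm. Since $\Psi$ strongly exposes $y$, the pair $(y,w)$ is a limit of pairs $(a_n,qb_n)$ with $(a_n,b_n)\in\mathcal D$. Moreover, for every $\sigma>0$ there is $A(\sigma)<\infty$ such that all $(a,b)\in\mathcal D$ satisfy
\begin{align}
\|a-y\|&\le\sigma+A(\sigma)\Psi(y-a),\label{eq:ex1}\\
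|qb|^2-|w|^2&\le\sigma+A(\sigma)\Psi(y-a).\label{eq:ex2}
\end{align}
Indeed, $\Psi(y-a)\ge0$, and the left hand sides are bounded and are at most $\sigma$ when $\Psi(y-a)$ is small enough.

\emph{Step 2: a good cell.} Let $\beta>0$. It will be fixed in Step 3, depending only on $m,N,B$ and $D$. Put $A=A(\beta^2/2)$, and choose a multiple $W$ of $m$ with $2AD\|\Psi\|/W\le\beta^2/4$.

Let $\zeta>0$. By the Lebesgue differentiation theorem, some plate $P$ contains an axis-parallel square $V$ over which the averages of $\partial_1f$ and $q\partial_2f$ are within $\zeta$ of $y$ and $w$. Consider a large stage $k$ with $(m_k,N_k,W_k)=(m,N,W)$, and write $r=r_k$. The cells contained in $V$ form a rectangle $V_k$, and these rectangles exhaust $V$ as $k\to\infty$. For almost every $x\in V_k$ define
\[
f^{\mathrm h}(x)=f(x+rg_i),\qquad f^{\mathrm v}(x)=f(x+rg_j),
\]
where $i$ and $j$ are the colours of the horizontal and vertical strips containing $x$. Both maps are within $Dr$ of $f$, and their pairs of partial derivatives lie in $\mathcal D$ almost everywhere.

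We compare averages over $V_k$ by integrating along lines. Each horizontal line keeps one horizontal colour across $V_k$, and each vertical line keeps one vertical colour. Hence
\[
\avg_{V_k}(\partial_1f^{\mathrm h}-\partial_1f)\to0,\qquad\avg_{V_k}(\partial_2f^{\mathrm v}-\partial_2f)\to0\qquad\text{as }k\to\infty .
\]
Integrating across each vertical strip, which has width $Wr$, gives
\[
\Big\|\avg_{V_k}(\partial_1f^{\mathrm v}-\partial_1f)\Big\|\le2D/W .
\]
Now average \eqref{eq:ex1} for $f^{\mathrm h}$, with $\sigma=\beta/(2W)$, and \eqref{eq:ex2} for $f^{\mathrm v}$, with $\sigma=\beta^2/2$. Use also the identity $|qb-w|^2=|qb|^2-|w|^2+2\langle w,w-qb\rangle$. If $\zeta$ is small enough and $k$ is then large enough, we obtain
\[
\avg_{V_k}\|\partial_1f^{\mathrm h}-y\|\le\beta/W,\qquad\avg_{V_k}|q\partial_2f^{\mathrm v}-w|^2\le\beta^2 .
\]
Consequently there is a cell over which $W\|\partial_1f^{\mathrm h}-y\|+|q\partial_2f^{\mathrm v}-w|$ has average at most $2\beta$.

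Identify this cell with $[0,NW]\times[0,N]$, and put $f_i(s,t)=r^{-1}f(\pi(s,t)+rg_i)$. This is a $D$-Lipschitz map on the union of the two strips of colour $i$. The cell has area $N^2W$, and each vertical strip has $W/m$ columns. So for each colour $i$ there is a column $[s_i-m,s_i]\times[0,N]$ of that colour such that
\begin{equation}\label{eq:int}
\int_{i-1}^i\!\int_0^{NW}\|\partial_sf_i-y\|\,ds\,dt\le2\beta N^2,\qquad
\int_{s_i-m}^{s_i}\!\int_0^N|q\partial_tf_i-w|\,dt\,ds\le2\beta N^2m .
\end{equation}

\emph{Step 3: two colours with nearly the same offset modulo $Z$.} Let $t_i=i-\frac12$. For fixed $s,s'\in[0,NW]$, the function
\[
t\mapsto\|f_i(s',t)-f_i(s,t)-(s'-s)y\|
\]
is $2D$-Lipschitz on $[i-1,i]$, and by \eqref{eq:int} its integral is at most $2\beta N^2$. It is therefore uniformly small when $\beta$ is small, independently of $W$. The same reasoning applies across the columns. We can thus fix $\beta$, depending only on $m,N,B$ and $D$, so that
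\begin{align}
\|f_i(s',t_i)-f_i(s,t_i)-(s'-s)y\|&\le1/(Bm)&&\text{for }s,s'\in[0,NW],\label{eq:hor}\\
|qf_i(s_i,t')-qf_i(s_i,t)-(t'-t)w|&\le1/m&&\text{for }t,t'\in[0,N].\label{eq:ver}
\end{align}

For $i\ne j$, the point $(s_j,t_i)$ lies in the horizontal strip of colour $i$ and in the vertical strip of colour $j$. Define
\[
u_i=qf_i(s_i,t_i)-s_i\,qy-t_iw,\qquad z_{ij}=f_j(s_j,t_i)-f_i(s_j,t_i).
\]
Since $\|g_j-g_i\|=\sqrt2$, we have $\sqrt2\le\|z_{ij}\|\le\sqrt2D$. By \eqref{eq:hor} for the colour $i$ and \eqref{eq:ver} for the colour $j$,
\[
|qz_{ij}-(u_j-u_i)|\le2/m .
\]
In particular every $u_j$ lies within $4BD$ of $u_1$. By the choice of $N$, there are $i\ne j$ with $|u_j-u_i|\le1/m$, and then $|qz_{ij}|\le3/m$. So there is $z\in Z$ with
\[
\|z-z_{ij}\|\le4/m,\qquad\|z\|\ge\sqrt2-4/m\ge1 .
\]

\emph{Step 4: the ramp.} Consider the segment from $\pi(s_j-m,t_i)+rg_i$ to $\pi(s_j,t_i)+rg_j$, which has length $r\sqrt{m^2+2}$. After translation by a vector of length $r/m$, it lies in a ramp and is parallel to the direction of that ramp. Therefore
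\[
\|f_j(s_j,t_i)-f_i(s_j-m,t_i)\|\le\Gamma\sqrt{m^2+2}+2D/m .
\]
By \eqref{eq:hor}, the vector on the left is within $5/m$ of $my+z$. Dividing by $m$ and using $\Gamma,D\ge1$, we get
\[
\|y+z/m\|\le\Gamma(1+m^{-2})+7Dm^{-2}\le\Gamma(1+8Dm^{-2}).
\]
Comparison with \eqref{eq:auc} gives $(1-m^{-2})(1+\bar\delta-m^{-2})\le1+8Dm^{-2}$. Hence $(1-m^{-2})\bar\delta\le10Dm^{-2}$, and \eqref{eq:goal} follows because $m\ge10$. \qed

\end{document}
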